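# Growth of a wetting layer in the two-dimensional stochastic Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Glauber dynamics of the Ising model in a half plane, at any temperature below the critical one. The boundary is a wall of plus spins, all other spins are initially minus, and a bulk field of strength $\lambda\ge0$ favors the minus phase. We prove that the mean thickness $h_t$ of the plus layer growing on the wall obeys
$$c_1\min\{t^{1/4},\lambda^{-1/3}\}\le h_t\le c_2\min\{t^{1/4},\lambda^{-1/3}\}$$
for large $t$ and small $\lambda$. At coexistence this is the $t^{1/4}$ law predicted by Lipowsky, with no logarithmic correction. Dunlop, Ferrari and Fontes obtained it at zero temperature, up to a logarithm. The lower bound rests on the fact that a free Ising interface of length $N$ can be shifted by one lattice unit with a flow of energy $O(N)$. The upper bound comes from an entropy production estimate.

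## 1 Introduction

Let $\sigma_t$ be the spin system on the half plane $\mathbb H=\mathbb Z\times\{1,2,\dots\}$ with generator
$$\mathcal Lf(\sigma)=\sum_x\big(p_x(\sigma)-\mathbf 1\{\sigma(x)=1\}\big)\nabla_xf(\sigma),\qquad p_x(\sigma)=\tfrac12+\tfrac12\tanh\Big(\beta\sum_{y\sim x}\sigma(y)-\lambda\Big).\tag{1.1}$$
Here $\nabla_xf(\sigma)$ is the value of $f$ with the spin at $x$ set to $+1$, minus its value with that spin set to $-1$. The spins of row $0$, the *wall*, are frozen to $+1$. We take $\beta>\beta_c$ and $\lambda\ge0$, and start with all spins of $\mathbb H$ equal to $-1$.

Thus each spin is resampled at rate one from the Ising measure given its neighbors. Far from the wall the system settles into the minus phase, whose magnetization at $\lambda=0$ is $-m^*<0$. Next to the wall a layer of the plus phase appears. The interface between the two phases rises only because the wall suppresses its downward fluctuations. We measure the thickness of the layer by the excess magnetization of a column,
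$$h_t=\frac1{2m^*}\sum_{j\ge1}\big(\mathbb E\sigma_t(0,j)+m^*\big)^+.\tag{1.2}$$
A column in the plus phase up to height $h$, and in the minus phase above it, gives the value $h$. We determine the order of $h_t$.

**Theorem 1.3.** *Fix $\beta>\beta_c$. There are positive constants $c_1,c_2,t_0,\lambda_0$ such that, for all $t\ge t_0$ and $0\le\lambda\le\lambda_0$,*
$$c_1\min\{t^{1/4},\lambda^{-1/3}\}\le h_t\le c_2\min\{t^{1/4},\lambda^{-1/3}\}.\tag{1.4}$$

At $\lambda=0$ the layer therefore grows exactly like $t^{1/4}$. For $\lambda>0$ it needs a time of order $\lambda^{-4/3}$ to reach the order of its final thickness. We do not identify a limit for $t^{-1/4}h_t$, and we do not treat walls with weakened couplings.

The starting point is the paper of Dunlop, Ferrari and Fontes (2002). They studied a zero-temperature version with a diagonal wall, in which the interface is a lattice path moving by corner flips. They bounded its mean height between $c_1t^{1/4}$ and $c_2t^{1/4}\log t$, and their simulations suggested a logarithmic correction. Theorem 1.3 establishes the exponent in the whole phase coexistence region, and shows that there the mean thickness has no such correction.

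In equilibrium the picture is well understood. Ioffe, Ott, Velenik and Wachtel (2020) proved that an interface along a wall converges to a Brownian excursion. The thickness $\lambda^{-1/3}$ was obtained up to logarithms by Velenik (2004). It was obtained sharply, in boxes of side of order $1/\lambda$, by Ganguly and Gheissari (2021) and by Ioffe, Ott, Shlosman and Velenik (2022). What is new in (1.4) is the dependence on time.

The growth exponent goes back to the scaling theory of Lipowsky (1985) and was seen in simulations by Mon, Binder and Landau (1987). Rigorous results have concerned effective models, where the interface is the graph of a function. See Ferrari, Fontes, Niederhauser and Vachkovskaia (2004) and Deuschel and Nishikawa (2007) for growth from the wall, and Funaki and Olla (2001), Etheridge and Labbé (2015) and Faugère and Labbé (2025) for scaling limits.

At positive temperature, overhangs and bubbles destroy the link with the exclusion process and with the discrete heat equation. Bounds on the relaxation time of the Ising interface were obtained by Martinelli (1994), Martinelli and Toninelli (2010), and Lubetzky, Martinelli, Sly and Toninelli (2013). The best one in the literature, due to Ganguly and Gheissari (2026), is a polynomial of unspecified degree. For (1.4) we need an interface of length $N$ to move by $\sqrt N$ in time $O(N^2)$, with no loss at all.

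For the lower bound we borrow from Dunlop, Ferrari and Fontes the idea of comparing with a *free* interface, which does not see the wall. Put
$$\mathcal E(\mu,g)=\sum_z\mu\big[(\nabla_zg)^2\big],$$
and let $\nu_k$ be the Ising measure in a strip of width $2N$ with an interface anchored at height $k$. The main estimate, Proposition 4.2, says roughly that
$$|\nu_{k+1}(g)-\nu_k(g)|^2\le CN\,\mathcal E(\nu_k,g).\tag{1.5}$$
This can be read as a lower bound on the mobility of Spohn (1993). For $k\le0$ the wall dynamics can only push $\nu_k$ upwards. As a consequence $\int_0^\infty\mathcal E(\nu_k,e^{t\mathcal L}f)\,dt$ is bounded for bounded increasing $f$. Adding $\sqrt N$ copies of (1.5) then gives the time scale $N^2$.

To prove (1.5) we shift the interface one site at a time. This is a canonical path argument in the tradition of Jerrum and Sinclair (1989) and Martinelli (1994). As in Ganguly and Gheissari (2026), the interface and the two phases around it are handled separately. A defect of size $s$ in the interface has probability $e^{-cs}$, and we choose the order of the sites so that crossing it costs only $e^{C\sqrt s\log s}$.

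For the upper bound we start from an interface confined to a tube, which has small relative entropy. We bound its displacement by the entropy production, as in Guo, Papanicolaou and Varadhan (1988). The test function ignores small contours, in the spirit of Bodineau and Martinelli (2002).

Section 2 contains the equilibrium estimates and Section 3 the estimates on relaxation inside one phase. Section 4 proves (1.5), and Section 5 proves Theorem 1.3.

## 2 The free interface

Constants $C,c>0$ depend only on $\beta$ and may change from line to line. Distances are in the maximum norm, $B(y,s)$ is the ball of radius $s$ around $y$, and $e_2=(0,1)$. We write $\pi^\pm_V$ for the zero-field Ising measure in $V\subset\mathbb Z^2$ with all other spins frozen to $\pm1$, and $\pi^\pm$ when $V=\mathbb Z^2$. Measures in infinite sets, and identities between them, are obtained as limits from finite ones. We freely use the FKG inequality, attractiveness and finite speed of propagation; see Liggett (1985).

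**Contours.** Add to $\mathbb Z^2$ the diagonals $\{x,x+(1,1)\}$, which carry no energy. Bonds and diagonals are called *links*, and they triangulate the plane. A *chain* is a self-avoiding path in the dual hexagonal graph, identified with the sequence of links it crosses.

Each triangle has zero or two links with opposite spins at their ends. These links therefore split into disjoint chains, the *contours*. This is the usual splitting rule. For a set $\Gamma$ of links, $|\Gamma|$ is its cardinality, $\|\Gamma\|$ is the number of bonds in it, and $P(\Gamma)$ is the set of endpoints of its links.

**The pure phase.** Let $\varphi$ be the random cluster measure on the dual square lattice at the dual temperature. It is subcritical. By Hutchcroft (2020), the number of bonds in the cluster $\mathcal C_0$ of a given vertex satisfies
$$\varphi(|\mathcal C_0|\ge n)\le Ce^{-cn}.\tag{2.1}$$
For every $V$, the Edwards–Sokal coupling (Grimmett (2006)) places the contours of $\pi_V^+$ inside the clusters of a dual configuration dominated by $\varphi$. At least half of the links of a closed contour are bonds, so the contours inside a cluster $\mathcal C$ have total length at most $2|\mathcal C|$.

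Let $Y$ be a finite set of dual vertices and $\chi\ge0$ a nondecreasing function. Exploring the clusters that meet $Y$ one after the other leaves free boundary conditions, and this gives
$$\varphi\Big[\exp\sum_{\mathcal C\cap Y\ne\emptyset}|\mathcal C|\chi(|\mathcal C|)\Big]\le\varphi\big[e^{|\mathcal C_0|\chi(|\mathcal C_0|)}\big]^{|Y|}.\tag{2.2}$$
The sum on the left is increasing in the configuration, so the bound also holds for measures dominated by $\varphi$.

A path of minus spins is surrounded by a contour. Hence, under $\pi_V^+$, a minus path joins $y$ to distance $s$ with probability at most $Ce^{-cs}$. Revealing the minus clusters that meet the complement of $B(y,s)$ leaves a plus boundary condition inside this ball. So there is $c_0>0$ with
$$0\le\pi^+_{V\cap B(y,s)}(\sigma(y))-\pi^+_V(\sigma(y))\le Ce^{-c_0s}.\tag{2.3}$$
Write $\pi^+_V[P]$ for the probability that all spins in a finite set $P$ are plus. Condition on these spins one at a time, noting that each conditional probability is at least $1/2$. By (2.3), for $V'\subset V$,
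$$1\le\frac{\pi^+_{V'}[P]}{\pi^+_V[P]}\le\exp\Big(C\sum_{y\in P}e^{-c_0\operatorname{dist}(y,V\setminus V')}\Big).\tag{2.4}$$

**The line.** Let $\Sigma=[-N,N]\times\mathbb Z$. Its *sides* are the columns $\pm N$, and $\Sigma^\circ$ is the rest. Let $\nu_{k,l}$ be the zero-field measure in $\Sigma^\circ$ with the following boundary condition: the left side is plus up to height $k$, the right side is plus up to height $l$, and both are minus above. Put $\nu=\nu_{0,0}$. There is a single open contour $\gamma$, which we call the *line*. It runs from a link $a$ on the left side to a link $b$ on the right side. Let $D(\gamma)$ be the set of sites below it.

More generally, a *region* is a set $D\subset\Sigma$ that differs from the lower half strip in finitely many sites and meets the sides in half lines, ending at heights $k$ and $l$. Let $\partial D$ be the set of links of $\Sigma$ with exactly one end in $D$. Let $E_D$ be the event that the spins of $P(\partial D)$ are plus in $D$ and minus outside $D$. On $E_D$, the set $\partial D$ consists of the line and possibly some closed contours.

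Put $\pi_D=\nu_{k,l}(\,\cdot\mid E_D)$. This is the product of a measure $\pi^+_U$ inside $D$ and a measure $\pi^-_{U'}$ outside $D$. Define the weights
$$w_V(\Gamma)=e^{-2\beta\|\Gamma\|}\,\pi_V^+[P(\Gamma)],\qquad w=w_{\Sigma^\circ}.\tag{2.5}$$
Flipping all spins outside $D$ shows that
$$\nu_{k,l}(E_D)=w(\partial D)/Z_{k,l},\tag{2.6}$$
where $Z_{k,l}$ is the total weight of the lines. The analogous formula holds in a rectangle. The ratios $Z_{k,l}/Z_{0,0}$ with $k,l\in\{0,1\}$ are bounded above and below, since at most two boundary spins change.

**Known estimates.** Let $\tau$ be the surface tension, viewed as a norm on $\mathbb R^2$, and let $\tau_0=\tau(1,0)$. Put $G(u,v)=(1+|u-v|)^{-1/2}e^{-\tau(v-u)}$, where links are identified with their midpoints. We use the following facts. The first three are collected in Section 2 of Lubetzky, Martinelli, Sly and Toninelli (2013).

The two-point function of the dual model is at most $CG(u,v)$. The sharp triangle inequality gives $\tau(d,k)\ge\tau_0d+c(\sqrt{d^2+k^2}-d)$ for $d\ge0$. Hence, if $v$ ranges over the links at horizontal distance $d$ from $u$,
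$$\max_vG(u,v)\le C(1+d)^{-1/2}e^{-\tau_0d},\qquad\sum_vG(u,v)\le Ce^{-\tau_0d}.\tag{2.7}$$
Greenberg and Ioffe (2005) proved that
$$Z_{0,0}\ge cN^{-1/2}e^{-2\tau_0N}.\tag{2.8}$$
They also proved the *invariance principle*: under $\nu$, the line rescaled by $N$ horizontally and $\sqrt N$ vertically converges in law, in Hausdorff distance, to the graph of a nondegenerate Brownian bridge.

**Lemma 2.9.** *Let $V$ be $\Sigma^\circ$ or a rectangle. Let $\alpha$ be a chain that enters the domain through a boundary link and stops at a link $u$. Summing over the chains $\alpha'$ that continue $\alpha$ in the domain,*
$$\sum_{\alpha'\text{ ends at }v}w_V(\alpha\alpha')\le Cw_V(\alpha)G(u,v),\qquad\sum_{|\alpha'|\ge n}w_V(\alpha\alpha')\le Cw_V(\alpha)e^{-cn}.\tag{2.10}$$

**Proof.** This is the random line argument of Pfister and Velenik (1999). For a subgraph $\mathcal H$ of the hexagonal graph, let $Z(\mathcal H)$ be the sum of $e^{-2\beta\|\eta\|}$ over its even subgraphs $\eta$. If $\mathcal H$ is dual to the domain, then
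$$w_V(\alpha)=e^{-2\beta\|\alpha\|}Z(\mathcal H\setminus\alpha)/Z(\mathcal H),$$
where $\mathcal H\setminus\alpha$ is obtained by deleting the triangles traversed by $\alpha$.

The first sum, divided by $w_V(\alpha)$, is thus bounded by a constant times the high temperature expansion of a two-point function on $\mathcal H\setminus\alpha$. The model is at the dual temperature, with infinite couplings across the diagonals. By Griffiths' inequality, this two-point function is at most that of the whole dual square lattice.

A high temperature configuration with two sources can be coupled so as to lie inside the random cluster configuration conditioned to connect them. See Grimmett and Janson (2009) and Aizenman, Duminil-Copin, Tassion and Warzel (2019). A chain with $n$ links then forces a cluster with at least $n/2-2$ bonds. Summing over the endpoint and using (2.1) gives the second bound. $\square$

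For an interval $I$ of columns, let $\gamma(I)$ be the shortest subchain of $\gamma$ containing all its links that have an end in those columns.

**Lemma 2.11.** *For all $N$, $I$ and $n$ we have $\nu(|\gamma(I)|\ge n)\le Ce^{C|I|-cn}$.*

**Proof.** Let $u$ and $v$ be the first and last links of $\gamma(I)$. Cut $\gamma$ at $u$ and $v$, and apply (2.10) to the three pieces, starting with the last one. The probability is at most
$$\frac C{Z_{0,0}}\sum_{u,v}G(a,u)\,e^{-c(n+|u-v|)}\,G(v,b).$$
Let $d_a$ and $d_b$ be the distances from $I$ to the two sides, so that $d_a+d_b\ge2N-|I|$. Suppose that $d_b\ge d_a$; the other case is symmetric. Use the first bound in (2.7) for $G(v,b)$, sum over $v$, and then use the second bound for the sum over $u$. The double sum is at most $C|I|(1+d_b)^{-1/2}e^{-\tau_0(d_a+d_b)-cn}$. Since $N/(1+d_b)\le C|I|$, the claim follows from (2.8). $\square$

**Local scales.** Fix a large constant $A$. For $j\in\mathbb Z$, let $s_j=s_j(\gamma)$ be the least integer $s\ge4$ such that
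$$|\gamma([j-d,j+d])|\le A(d+s)\qquad\text{for all integers }d\ge0.\tag{2.12}$$
By the definition and by Lemma 2.11,
$$|s_j-s_{j'}|\le|j-j'|,\qquad\nu(s_j\ge s)\le Ce^{-s}.\tag{2.13}$$
We also put $\omega(j)=\sum_{y\in P(\gamma)}e^{-c_0|y_1-j|}$. Note that $\omega(j)\le Cs_j$.

**Lemma 2.14.** *Let $\ell$ be large, let $q=\lceil\sqrt\ell\,\rceil$, and let $N\ge\ell^2$ be a multiple of $\ell$. Let $\pi$ be the zero-field measure in $\Lambda=(-N,N)\times[1,N]$, with boundary spins plus at heights at most $3q$ and minus above. Let $\mathcal T$ be the event that no site of $P(\gamma)$ is higher than $5q$. Then*
$$\pi(\mathcal T)\ge e^{-CN/\ell},\qquad\pi(e^{c|\gamma|})\le e^{CN}.$$

**Proof.** The second bound follows from (2.10), because a straight line has weight at least $e^{-CN}$.

For the first bound, work in the strip of half width $\ell$. Let $\alpha$ be the part of the line up to its first crossing of a vertical link of column $0$, and let $k$ be the height of that crossing. Let $\mathcal A_\pm$ be the set of such chains that satisfy
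$$\pm k\ge0,\qquad P(\alpha)\subset\{|y_2|\le q\},\qquad\sum_{y\in P(\alpha)}e^{-c_0(y_1+\ell)}\le A_1.$$
The last sum is at most $\omega(-\ell)$, which is tight by (2.13). Together with the invariance principle, this gives $\nu(\alpha\in\mathcal A_\pm)\ge c$ for a large constant $A_1$.

Sum out the rest of the line using (2.10) and (2.7), and compare with (2.8). The factors $\ell^{-1/2}$ cancel, leaving $\sum_{\mathcal A_\pm}w(\alpha)\ge ce^{-\tau_0\ell}$. By (2.4) and the last condition defining $\mathcal A_\pm$, the same holds with $w_{\mathbb Z^2}$ in place of $w$.

Now build lines in $\Lambda$ by concatenating $2N/\ell-1$ translated pieces. Use $\mathcal A_+$ when the current height is at most $3q$, and $\mathcal A_-$ otherwise. The junctions stay at heights in $[2q,4q]$. Finish with a chain of $O(\ell)$ links leading to $b$.

The pieces lie between consecutive multiples of $\ell$, so different choices give different lines, all in $\mathcal T$. By FKG, $w_\Lambda\ge w_{\mathbb Z^2}$, and the weight of a concatenation is at least the product of the weights of its pieces. Hence $\mathcal T$ has weight at least $e^{-CN/\ell-2\tau_0N}$. By (2.10), the total weight of all lines is at most $Ce^{-2\tau_0N}$. $\square$

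## 3 Relaxation inside one phase

In this section $\mathcal L$ is the generator (1.1) in a finite set $W$, with arbitrary frozen spins outside $W$ and $0\le\lambda\le1$. We write $f_t=e^{t\mathcal L}f$. If $f$ is increasing, so is $f_t$.

Call a probability measure $\mu$ a *subsolution* if $\mu(\mathcal L\psi)\ge0$ for every increasing function $\psi$ of the spins in $W$. Call it a *supersolution* if the reverse inequality holds. By (1.1), $\mu$ is a subsolution if, for each $z\in W$, its conditional probability of a plus at $z$ given all other spins is at most $p_z$. It is a supersolution if this probability is always at least $p_z$.

**Lemma 3.1.** *Let $f$ be increasing with values in $[0,1]$. If $\mu$ is a subsolution or a supersolution, then $\int_0^\infty\mathcal E(\mu,f_t)\,dt\le C$. For a subsolution, $\mu(f_t)$ is nondecreasing in $t$.*

**Proof.** The last claim is immediate. Put $u=f_t$ for a supersolution and $u=1-f_t$ for a subsolution. In both cases $\mu(\mathcal L(u^2))\le0$. All flip rates are at least $c$, so
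$$\frac d{dt}\mu(u^2)=2\mu(u\mathcal Lu)\le\mu(\mathcal L(u^2))-c\,\mathcal E(\mu,u)\le-c\,\mathcal E(\mu,f_t).$$
Integrate in $t$. $\square$

Let $T(n)$ be the least constant such that $\operatorname{Var}_{\pi_U^+}(g)\le T(n)\,\mathcal E(\pi_U^+,g)$ for all $U\subset B(0,n)$ and all functions $g$ of the spins in $U$. We use two known bounds.

- Canonical paths that flip the sites in lexicographic order give $T(n)\le Ce^{Cn}$. The argument in Martinelli (1994) applies to any subset of a box.
- For every $\beta>\beta_c$, the mixing time in a square of side $L=2^k-1$ with plus boundary condition is at most $L^{C\log L}$. This is Corollary 2 of Lubetzky, Martinelli, Sly and Toninelli (2013).

**Lemma 3.2.** *For $n\ge2$,*
$$T(n)\le n^{C\log n}.\tag{3.3}$$
*Moreover, for every $V\subset\mathbb Z^2$, every $y\in V$ and every local function $g$,*
$$\big|\pi^+_{V\setminus\{y\}}(g)-\pi^+_V(g)\big|^2\le C\sum_{z\in V}e^{-c|z-y|}\,\pi^+_V\big[(\nabla_zg)^2\big].\tag{3.4}$$

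**Proof.** We first show that, for every $n$,
$$\big|\pi^+_{V\setminus\{y\}}(g)-\pi^+_V(g)\big|\le C\sum_{s=0}^ne^{-cs}\Big(T(s)\sum_{z\in V\cap B(y,s)}\pi_V^+[(\nabla_zg)^2]\Big)^{1/2}+Ce^{-cn}\|g\|_\infty.\tag{3.5}$$
The left side is at most $|\operatorname{Cov}(g,\sigma(y))|$, computed under $\pi_V^+$.

Let $U_s$ be the set of sites of $V\cap B(y,s)$ that neither belong to nor neighbor a minus cluster meeting the complement of $B(y,s)$. Let $\mathcal F_s$ be generated by $U_s$ and the spins outside $U_s$. The sets $U_s$ increase and the $\sigma$-fields $\mathcal F_s$ decrease. Given $\mathcal F_s$, the law of the spins in $U_s$ is $\pi^+_{U_s}$.

Put $m_s=\pi_V^+(\sigma(y)\mid\mathcal F_s)$ and $m_{-1}=\sigma(y)$. With probability at least $1-Ce^{-cs}$, the set $U_s$ contains $V\cap B(y,s/2)$. So (2.3) gives $\|m_s-\pi^+_V(\sigma(y))\|_2\le Ce^{-cs}$. Now write
$$\operatorname{Cov}(g,\sigma(y))=\sum_{s=0}^n\pi_V^+\Big[\big(g-\pi_V^+(g\mid\mathcal F_s)\big)(m_{s-1}-m_s)\Big]+\operatorname{Cov}(g,m_n).$$
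The Cauchy–Schwarz inequality and the definition of $T(s)$ yield (3.5).

To prove (3.3), let $U\subset B(0,n)$, and let $Q\supset U$ be a square of side $2^k-1\le Cn$. Run the zero-field dynamics in $U$ with plus boundary condition, and let $f$ be increasing with values in $[0,1]$. Remove the sites of $Q$ one at a time, those outside $U$ first. This gives sets $Q=V_0\supset V_1\supset\dots\supset\emptyset$. Each $\pi^+_{V_i}$ is a subsolution if $V_i\supset U$, and a supersolution if $V_i\subset U$.

Apply (3.5) at each removal, truncated at $C\log n$ and with the bound $T(s)\le Ce^{Cs}$. Writing $+$ and $-$ for the constant configurations, we get
$$f_t(+)-\pi_Q^+(f_t)\le n^C\sum_i\mathcal E(\pi^+_{V_i},f_t)^{1/2}+\tfrac18.$$
By Lemma 3.1, the right side is at most $1/4$ for some $t\le t_1:=n^{C'}$, with $C'$ large.

Let $t_2\le n^{C\log n}$ be the mixing time in $Q$. The dynamics in $U$ dominates the one in $Q$, so $f_{t+t_2}(-)\ge\pi_Q^+(f_t)-1/4$. Also $f_{t+t_2}(+)\le f_t(+)$. Thus running for time $t_1+t_2$ at least halves the oscillation of every increasing function. Increasing functions span all functions, so the spectral gap is at least $\log2/(t_1+t_2)$. This proves (3.3).

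Finally, insert (3.3) in (3.5), let $n\to\infty$, and use Cauchy–Schwarz to obtain (3.4). $\square$

## 4 Moving the free interface

Fix a finite set $R\subset\Sigma^\circ$; later it will be a row acting as a ceiling. A prime on a measure means conditioning on all spins of $R$ being minus. If a region $D$ does not meet $R$, then
$$\nu_{k,l}(E_D)\le\nu'_{k,l}(E_D).\tag{4.1}$$
Indeed, the event that $R$ is minus is at least as likely under $\pi_D$ as under $\pi^-_{\Sigma^\circ}$, and at least as likely under $\pi^-_{\Sigma^\circ}$ as under $\nu_{k,l}$.

**Proposition 4.2.** *Let $\mathcal G$ be a set of lines for $\nu$ such that neither $D(\gamma)$ nor $D(\gamma)+e_2$ meets $R$. For every local function $g$ of the spins in $\Sigma^\circ$,*
$$\sum_{\gamma\in\mathcal G}\nu(\gamma)\,\big|\pi'_{D(\gamma)+e_2}(g)-\pi'_{D(\gamma)}(g)\big|\le C\Big(N\sum_{k,l\in\{0,1\}}\mathcal E(\nu'_{k,l},g)\Big)^{1/2}.$$

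**Proof.** We pass from $D(\gamma)$ to its translate by changing one site at a time.

*One site.* Let $D_1$ and $D_2$ be regions that avoid $R$ and differ only at a site $x$. We claim that
$$|\pi'_{D_1}(g)-\pi'_{D_2}(g)|^2\le C\sum_ze^{-c|z-x|}\,(\pi'_{D_1}+\pi'_{D_2})\big[(\nabla_zg)^2\big].\tag{4.3}$$
Under $\pi'_{D_i}$, condition successively on the spins at $x$ and at its six neighbors being plus in $D_i$ and minus outside $D_i$. Each conditioning fixes a spin to the sign of its own phase, so it at most doubles the measure. Its effect on the mean of $g$ is bounded by (3.4), applied with the spins of the other phase held fixed.

After these conditionings the two measures differ only in the value of the spin at $x$. The two means then differ by a mean of $\nabla_xg$. This proves (4.3).

*The order of the sites.* Fix $\gamma$ and write $D=D(\gamma)$. Call a column $j$ a *cut* if $\omega(j)\le A_2\sqrt{s_j}$, where $A_2$ is a large constant.

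Every column $j$ has a cut within distance $\sqrt{s_j}$ on each side. To see this, note that by (2.12) the sum of $\omega$ over the next $\lfloor\sqrt{s_j}\rfloor$ columns is at most $Cs_j$. So one of them, say $j'$, has $\omega(j')\le C\sqrt{s_j}$. By (2.13), $s_{j'}\ge s_j/2$, so $j'$ is a cut.

Consecutive cuts $j_-<j_+$ delimit a *slab* $(j_-,j_+]\times\mathbb Z$. Order the sites slab by slab from left to right. Inside a slab go row by row upwards, and inside a row from left to right. For an initial segment $S$ of this order, put
$$D_S=\big((D+e_2)\cap S\big)\cup(D\setminus S).$$
These are regions avoiding $R$, with $k,l\in\{0,1\}$, and they lead from $D$ to $D+e_2$. A change occurs only at the sites $x$ with $\{x-e_2,x\}\in\gamma$, which we call *steps*. There are at most $As_j$ steps in column $j$.

Fix a step $x$ in column $j$, put $s=s_j$, and let $S$ be the initial segment ending just before $x$ or at $x$. The boundary of $S$ is a polygonal curve, the *seam*. It consists of two vertical half lines along the cuts $j_\pm$, joined by a path of length $O(\sqrt s)$. Since $s_{j_\pm}\le2s$,
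$$\sum_{y\in P(\gamma)}e^{-c_0\operatorname{dist}(y,\,\mathrm{seam})}\le C\big(\omega(j_-)+\omega(j_+)+\sqrt s\big)\le C\sqrt s.\tag{4.4}$$
All links of $\partial D_S$ are within distance $3$ of $\gamma$. Hence at most $C\sqrt s$ links of $\gamma$ or of $\partial D_S$ are within distance $10$ of the seam. By (2.12), all of these lie within distance $Cs$ of $x$.

*Weights.* Let $\gamma_1$ and $\gamma_2$ be the sets of links of $\gamma$ at distance more than $3$ from the seam, inside and outside $S$ respectively. Put $P_i=P(\gamma_i)$. The set $\partial D_S$ consists of $\gamma_1+e_2$, $\gamma_2$ and at most $C\sqrt s$ other links. By FKG and vertical translation invariance,
$$w(\partial D_S)\ge e^{-C\sqrt s}\,w(\gamma_1)\,w(\gamma_2).$$
On the other hand, (2.4) and (4.4) give
$$\pi^+_{\Sigma^\circ}[P_1\cup P_2]\le e^{C\sqrt s}\,\pi^+_{\Sigma^\circ}[P_1]\,\pi^+_{\Sigma^\circ}[P_2],$$
and therefore $w(\gamma)\le e^{C\sqrt s}w(\gamma_1)w(\gamma_2)$. Let $\hat\nu=\sum_{k,l\in\{0,1\}}\nu'_{k,l}$. Using (2.6) and (4.1), we obtain the inequality between measures
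$$\nu(\gamma)\,\pi'_{D_S}\le Ce^{C\sqrt s}\,\mathbf 1_{E_{D_S}}\,\hat\nu.\tag{4.5}$$

*Counting.* Fix a configuration $\sigma$, a site $x$ and a value $s$. We claim that
$$\#\{\gamma:\ x\text{ is a step},\ s_{x_1}(\gamma)=s,\ \sigma\in E_{D_S}\}\le e^{C\sqrt s\log s}.\tag{4.6}$$
There are at most $Cs$ choices for the pair $j_\pm$, and hence for $S$.

The set $\partial D_S$ is the line of $\sigma$ together with some closed contours of $\sigma$. Each of these closed contours comes within distance $10$ of the seam, because $\gamma$ and $\gamma+e_2$ contain no closed chain. So they are specified by at most $C\sqrt s$ links within distance $Cs$ of $x$. This leaves at most $(Cs)^{C\sqrt s}$ choices for $D_S$.

Finally, $S$ and $D_S$ determine $D$ except at the sites $y\in S$ with $y+e_2\notin S$. There is one such site in each column of the slab, which leaves at most $2^{C\sqrt s}$ choices. This proves (4.6).

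*Conclusion.* Bound the left side of the proposition by a sum over lines and steps, using (4.3). Apply Cauchy–Schwarz with the weights $e^{s^{2/3}}$, where $s$ is the local scale of the step. By (2.13), the square of the first factor is at most
$$\sum_{j=-N}^N\nu\big(As_je^{s_j^{2/3}}\big)\le CN.$$
By (4.5) and (4.6), the square of the second factor is at most
$$C\sum_{s\ge4}e^{-s^{2/3}+C\sqrt s\log s}\sum_{x,z}e^{-c|z-x|}\,\hat\nu\big[(\nabla_zg)^2\big]\le C\,\mathcal E(\hat\nu,g).\qquad\square$$

## 5 Comparing the layer with the free interface

By attractiveness, $\mathbb E\sigma_t(x)$ and $h_t$ are nondecreasing in $t$ and nonincreasing in $\lambda$.

**Lemma 5.1.** *There are positive constants $c_3,c_4,C_1$ such that, for all large $N$,*
$$\mathbb E\sigma_t(0,j)\ge-m^*+c_3\qquad\text{whenever }\ t\ge C_1N^2,\quad\lambda\le c_4N^{-3/2},\quad1\le j\le\sqrt N.$$

**Proof.** By the invariance principle there is $\delta>0$ such that, for large $N$, the segment $\{0\}\times[1,\sqrt N]$ lies below the line with $\nu$-probability at least $\delta$. Put $\epsilon=\delta m^*/10$.

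Choose $K\ge2\sqrt N$, of order $\sqrt N$, such that the set $\mathcal G$ of lines with $P(\gamma)\subset\{|y_2|<K\}$ has $\nu(\mathcal G)\ge1-\epsilon$. Let the ceiling $R$ be row $2K$ of $\Sigma^\circ$, and put
$$W=(-N,N)\times[1,2K),\qquad W^+=(-N,N)\times(-2K,2K).$$
Take $c_4$ so small that switching on the field in $W$ or in $W^+$ multiplies any probability measure by a density between $1-\epsilon$ and $1+\epsilon$.

Let $f=\mathbf 1\{\sigma(0,j)=1\}$. Define $f_t$ using the dynamics in $W$ with field $\lambda$, plus spins on the wall, and minus spins on the other three sides. The half plane process dominates this dynamics. For $-K\le k\le0$, put
$$\mu_k=\sum_{\gamma\in\mathcal G}\nu(\gamma)\,\pi'_{D(\gamma)+ke_2}.$$

*The free interface at height $0$.* Put $p^*=(1-m^*)/2$. If $(0,j)$ is below the line, its spin is plus with conditional probability at least $p^*+m^*$. If it is above the line at distance at least $\log N$, this probability is at least $p^*-o(1)$, by (2.3). The remaining case has probability $o(1)$, uniformly in $j$, by the invariance principle. Hence $\mu_0(f)\ge p^*+9\epsilon-o(1)$.

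For $k,l\le0$, the measure $\nu'_{k,l}$ with the field switched on in $W$ is a subsolution. Indeed, its spins on the top and on the vertical sides of $W$ are minus, and its spins on row $0$ are at most those of the wall. By (4.1), $\mu_0\le\nu'_{0,0}$, and the difference has mass at most $\epsilon$. So the monotonicity in Lemma 3.1 gives, for all $t$,
$$\mu_0(f_t)\ge\mu_0(f)-3\epsilon\ge p^*+6\epsilon-o(1).\tag{5.2}$$

*Lowering the interface.* Lemma 3.1 also gives $\int_0^\infty\mathcal E(\nu'_{k,l},f_t)\,dt\le C$ for all $k,l\le0$. Apply Proposition 4.2, translated vertically, to each difference $\mu_{k+1}-\mu_k$ with $-K\le k<0$. By Cauchy–Schwarz in time,
$$\frac1{t_1}\int_0^{t_1}|\mu_0(f_t)-\mu_{-K}(f_t)|\,dt\le CK\sqrt{N/t_1}.\tag{5.3}$$
This is at most $\epsilon$ for a suitable $t_1$ of order $N^2$. So there is $t\le t_1$ with $\mu_{-K}(f_t)\ge p^*+5\epsilon-o(1)$.

For $\gamma\in\mathcal G$, the region $D(\gamma)-Ke_2$ lies below the wall and contains all sites of $\Sigma$ at heights at most $-2K$. On $W$, the measure $\pi'_{D(\gamma)-Ke_2}$ is therefore dominated by $\pi^-_{W^+}$. Let $\pi^{-,\lambda}_{W^+}$ be this last measure with the field switched on. Then
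$$\pi^{-,\lambda}_{W^+}(f_t)\ge p^*+4\epsilon-o(1).\tag{5.4}$$

*The initial relaxation.* Let $\eta_t$ be the dynamics in $W^+$ with field $\lambda$ and minus boundary condition, started from all minus. We have $\sigma_t\ge\eta_t$ on $W$. We check that the law of $\eta_N$ is within $o(1)$ of $\pi^{-,\lambda}_{W^+}$ in total variation.

At a site $x$, the process $\eta$ dominates the same dynamics run in $W^+\cap B(x,\log^2N)$. By (3.3) the latter has relaxation time $N^{o(1)}$, since the field changes measure and rates by bounded factors. So at time $N$ it is within $N^{-10}$ of its equilibrium. The equilibrium magnetization at $x$ differs from that of $\pi^{-,\lambda}_{W^+}$ by at most $N^{-10}$. This follows from the proof of (2.3), since the field only makes plus paths less likely.

Now couple $\eta$ monotonically with a stationary copy. The two differ somewhere at time $N$ with probability at most $C|W^+|N^{-10}$, which proves the claim.

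By (5.4) and the Markov property, $\mathbb P(\sigma_{N+t}(0,j)=1)\ge p^*+4\epsilon-o(1)$. Monotonicity in time finishes the proof. $\square$

For the upper bounds we use the notation of Lemma 2.14. Put $\bar\mu=\pi(\,\cdot\mid\mathcal T)$. Then $\bar\mu\le e^H\pi$ with $H=CN/\ell$. Let $\hat\sigma_t$ be the dynamics in $\Lambda$ with the boundary condition of $\pi$ and field $\lambda$, started from all minus. If $N\ge t^{3/2}$ is large, then
$$h_t\le1+\frac CN\sum_{x\in\Lambda}\big(\mathbb E\hat\sigma_t(x)+m^*\big)^+.\tag{5.5}$$
Indeed, by finite speed of propagation, $\sigma_t(x)=\hat\sigma_t(x)$ with probability at least $1-Ce^{-cN}$ for each $x$ with $|x|\le N/2$. For $j>N/2$ we compare instead with the process in the whole plane started from all minus, which is dominated by $\pi^-$. This gives $\mathbb E\sigma_t(0,j)\le-m^*+Ce^{-cj}$. Averaging over the columns $|x_1|\le N/2$ yields (5.5).

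**Lemma 5.6.** *If $\lambda=0$, then $h_t\le Ct^{1/4}$ for large $t$.*

**Proof.** Take $\ell=\lceil\sqrt t\,\rceil$, $N=\ell^3$ and $r=\lceil\log^2N\rceil$. Let $\bar\mu_t=\rho_t\pi$ be the law at time $t$ of the dynamics in $\Lambda$ started from $\bar\mu$. Then $\rho_t\le e^H$.

*The test function.* Call a contour *short* if it is closed and has at most $r$ links. Erase all short contours by flipping the spins they surround. Let $F(\sigma)$ be the number of plus spins in $\Lambda$ after this operation.

Given the line, a closed contour that is not short exists with probability at most $CN^2e^{-cr}$. Hence $\bar\mu(F)\le CNq$.

Let $\mathcal K$ be the set of sites of $\Lambda$ joined to the plus part of the boundary by a path of plus spins. No closed contour surrounds such a site, so $|\mathcal K|\le F$. Under $\pi$, given $\mathcal K$, the remaining spins have a law of the form $\pi_U^-$.

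By reversibility and attractiveness, the law of $\hat\sigma_t$ has a decreasing density with respect to $\pi$; this observation is used by Peres and Winkler (2013). So by FKG, given $\mathcal K$, each spin outside $\mathcal K$ has mean at most $-m^*$. Since $|\mathcal K|$ is an increasing function,
$$\sum_{x\in\Lambda}\big(\mathbb E\hat\sigma_t(x)+m^*\big)^+\le2\,\mathbb E|\mathcal K(\hat\sigma_t)|\le2\bar\mu_t(F).\tag{5.7}$$

*Its gradient.* Say that a contour is *at $z$* if it traverses one of the six triangles around $z$. There are at most three such contours, and flipping $z$ changes no other contour. Let $n_z(\sigma)$ be the length of the longest short contour at $z$, or $1$ if there is none.

For a pair $\{\sigma,\sigma'\}$ differing at $z$, let $\sigma^*$ be a member of the pair with the larger value of $n_z$. The erased configurations can differ only at $z$ and inside short contours at $z$. Therefore
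$$|\nabla_zF|\le Cn_z(\sigma^*)^2\le Cr^2.$$

If $\nabla_zF\ne0$, some contour at $z$ is not short in $\sigma$ or in $\sigma'$. Apart from the six links ending at $z$, the contours at $z$ consist of the same links in both configurations. So in $\sigma^*$ either the line is at $z$, or a closed contour with at least $r/4$ links is at $z$.

Let $X(\sigma)$ be the sum of $n_z(\sigma)^4$ over the sites $z$ having this last property in $\sigma$. With $\Gamma$ ranging over closed contours,
$$X\le C|\gamma|+C\sum_{\operatorname{dist}(\Gamma,\gamma)\le2}|\Gamma|\,(|\Gamma|\wedge r)^4+Cr^4\sum_{|\Gamma|\ge r/4}|\Gamma|.$$
Let $\theta=c'r^{-4}$ with $c'$ small. Given $\gamma$, the closed contours are distributed as those of $\pi^+_{\Lambda\setminus P(\gamma)}$. We separate the two sums by Cauchy–Schwarz and apply (2.2) to each of them.

For the first sum take $\chi(n)=C\theta(n\wedge r)^4$, with $Y$ a neighborhood of $\gamma$. For the second take $\chi(n)=Cc'\mathbf 1\{n\ge r/8\}$, with $Y$ the whole box. By (2.1),
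$$\pi(e^{\theta X}\mid\gamma)\le e^{C\theta|\gamma|}(1+Ce^{-cr})^{CN^2}\le2e^{C\theta|\gamma|}.$$
Lemma 2.14 and Jensen's inequality give $\pi(e^{\theta X})\le2e^{C\theta N}$. Hence, for all $t$,
$$\bar\mu_t(X)\le\theta^{-1}\log\big(e^H\pi(e^{\theta X})\big)\le Cr^4H+CN\le CN.\tag{5.8}$$

*Entropy production.* For a pair differing at one site, let $\kappa(\sigma,\sigma')$ be $\pi(\sigma)$ times the jump rate from $\sigma$ to $\sigma'$. It is symmetric and at most $\pi(\sigma^*)$. Put $d_t=|\sqrt{\rho_t(\sigma)}-\sqrt{\rho_t(\sigma')}|$, and let $\mathcal D_t=\sum\kappa\,d_t^2$, where the sum is over all such pairs.

The relative entropy of $\bar\mu_t$ starts below $H$ and decreases at rate at least $4\mathcal D_t$. Thus $\int_0^\infty\mathcal D_t\,dt\le H$. Since $|\rho_t(\sigma)-\rho_t(\sigma')|\le2d_t\sqrt{\rho_t(\sigma^*)}+d_t^2$, we have
$$\Big|\frac d{dt}\bar\mu_t(F)\Big|\le\sum\kappa\,|\rho_t(\sigma)-\rho_t(\sigma')|\,|F(\sigma)-F(\sigma')|\le C\sqrt{\mathcal D_t\,\bar\mu_t(X)}+Cr^2\mathcal D_t.$$
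Integrate and use (5.8):
$$\bar\mu_t(F)\le CNq+C\sqrt{tHN}+Cr^2H\le CN\sqrt\ell.$$
The lemma follows from (5.5) and (5.7). $\square$

**Lemma 5.9.** *If $\lambda>0$ is small, then $h_t\le C\lambda^{-1/3}$ for all $t$.*

**Proof.** Take $\ell=\lceil\lambda^{-2/3}\rceil$, and let $N$ be a multiple of $\ell$ larger than $\ell^2$ and $t^{3/2}$. Let $M=\sum_{x\in\Lambda}\sigma(x)$. Let $\pi^u$ and $\pi^{-,u}_\Lambda$ be the measures $\pi$ and $\pi^-_\Lambda$ tilted by $e^{-uM}$, and put $\Delta(u)=\pi^u(M)-\pi_\Lambda^{-,u}(M)$.

Under $\bar\mu$, the spins above height $5q$ are dominated by those of $\pi^-_\Lambda$. Therefore
$$\pi(e^{-\lambda M})\ge e^{-H}\bar\mu(e^{-\lambda M})\ge e^{-H-C\lambda Nq}\,\pi^-_\Lambda(e^{-\lambda M}).$$
It follows that
$$\int_0^\lambda\Delta(u)\,du=\log\frac{\pi_\Lambda^-(e^{-\lambda M})}{\pi(e^{-\lambda M})}\le H+C\lambda Nq\le CN\lambda^{2/3}.$$
So $\Delta(u)\le CN\lambda^{-1/3}$ for some $u\in[0,\lambda]$.

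With field $u$, the law of $\hat\sigma_t$ is dominated by $\pi^u$. Also $\pi_\Lambda^{-,u}(\sigma(x))$ is at most $-m^*$, and at most $\pi^u(\sigma(x))$. Hence the sum in (5.5), taken with field $u$, is at most $\Delta(u)$. Raising the field from $u$ to $\lambda$ can only decrease $h_t$. $\square$

**Proof of Theorem 1.3.** For the lower bound, apply Lemma 5.1 with
$$N=\big\lfloor\min\{(t/C_1)^{1/2},\,(c_4/\lambda)^{2/3}\}\big\rfloor,$$
which is large when $t_0$ is large and $\lambda_0$ is small. Each of the first $\lfloor\sqrt N\rfloor$ terms of the sum in (1.2) is at least $c_3$. This gives the first inequality in (1.4).

For the upper bound, Lemma 5.6 and monotonicity in $\lambda$ give $h_t\le Ct^{1/4}$, and Lemma 5.9 gives $h_t\le C\lambda^{-1/3}$. $\square$
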